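\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,booktabs,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\title{On the Rigidity of Johnson-Lindenstrauss Transforms\\ and a Conjecture of Lovett}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lower bounds on the cost of Johnson-Lindenstrauss transforms usually restrict the coefficients that the algorithm may use. The classical way around such restrictions is rigidity: showing that the embedding matrix is not a matrix of rank $r$ plus a sparse matrix. The standard argument finds a minor that the sparse part misses, and it cannot force a density above $\bigO(\lg n)/r$. We pass this barrier for every Johnson-Lindenstrauss matrix with $\pm1$ entries. If such a matrix embeds the $n$ standard basis vectors with distortion $\eps$, then the density must be at least $(\lg n\cdot\lg(1/\eps))^{1-\gamma}/r$. This holds for any fixed $\gamma>0$, for arbitrary real coefficients, and for ranks from $\mathrm{polylog}\,n$ up to $2^{\lg^{\Omega(1)}(1/\eps)}$.

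The same proof gives the exponent predicted by a 2013 conjecture of Lovett, in the sparse range. For $s\le r^{c(\gamma)}$, every real matrix of rank $r$ and density $s/r$ has an all-zero submatrix of relative size $\exp(-s^{1/2+\gamma}\,\mathrm{polylog}\,r)$. The exponent $1/2$ is best possible. For general real matrices, the previous bound had exponent $1$.
\end{abstract}

\section{Introduction}

Algorithms for high dimensional data often begin by mapping the data to fewer dimensions. For Euclidean distances this is justified by the following result~\cite{JL}.

\begin{theorem}[Johnson-Lindenstrauss lemma]
For every $0<\eps<1/2$, every set of $N$ points in $\R^n$ can be mapped to $\R^m$, with $m=\bigO(\eps^{-2}\lg N)$, so that all squared distances are preserved up to a factor $1\pm\eps$.
\end{theorem}

Many Johnson-Lindenstrauss (JL) transforms have the form $f(x)=Ax/\sqrt m$ for a sign matrix $A\in\{-1,+1\}^{m\times n}$. Examples are matrices with independent signs~\cite{Ach}, subsampled Hadamard matrices with random column signs~\cite{KW}, and the Toeplitz and circulant matrices of Hinrichs and Vyb\'iral~\cite{HV}.

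\subsection{Time Complexity}

Following Ailon and Chazelle~\cite{AC}, a long line of work has reduced the time needed to evaluate $f$; see e.g.~\cite{KN,JPSSS}. Freksen and Larsen~\cite{FL} showed that the speed of the Toeplitz construction has a price, as it may need $\Omega(\eps^{-2}\lg^2N)$ dimensions. Their result concerns one construction. To know when the search for faster transforms can stop, one needs limitations that apply to all of them.

\paragraph*{Lower Bounds.}
Nelson and Nguyen~\cite{NN} proved that JL matrices cannot be very sparse. Fandina, H{\o}gsgaard and Larsen~\cite{FHL} proved a time lower bound for linear algorithms with bounded coefficients. Neither result covers algorithms that produce huge intermediate values and later cancel them.

\paragraph*{Rigidity.}
Valiant~\cite{Val} introduced rigidity to handle arbitrary coefficients. The rigidity of $A$ at rank $r$ is the least number of non-zero entries of $S$ over all decompositions $A=L+S$ with $\rk L\le r$. Such a decomposition gives an embedding algorithm with $r$ auxiliary registers, in which a coordinate of $x$ updates those registers and the outputs named by its column of $S$.

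The bounds of Friedman~\cite{Fri}, Shokrollahi, Spielman and Stemann~\cite{SSS}, and Kashin and Razborov~\cite{KR} find a submatrix of rank above $r$ that $S$ leaves untouched, using only the number of non-zeros of $S$. For $m\le n$, this method stops at $\bigO(mn\lg n/r)$, because a random set of that many positions meets every $r\times r$ submatrix.

Two recent works go further for particular matrices. Alman~\cite{Alm} does so for the Walsh-Hadamard matrix over $\mathbb F_3$. Tomar~\cite{Tom}, assuming a theorem from an OpenAI preprint, obtains rigidity $(n^2/r)2^{\Omega(\sqrt{\lg r})}$ and superlinear circuit lower bounds for Kronecker products. Both use the algebraic structure of the matrix. Random Toeplitz matrices over $\mathbb F_2$ are also known to be rigid~\cite{GT}. None of these arguments derives rigidity from the JL property itself.

\paragraph*{Sparse Matrices of Low Rank.}
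Lovett~\cite{Lov} proposed another way past the barrier. He conjectured that a real matrix of rank $r$, in which a fraction $s/r<1/2$ of the entries is non-zero, has an all-zero submatrix of relative size $\exp(-\bigO(\sqrt s))$. The intersection matrix of all $\sqrt s$-element subsets of an $r$-element set shows that this would be optimal~\cite{Lov,SS,HMST}. Hunter, Milojevi\'c, Sudakov and Tomon~\cite{HMST} proved the bound $\exp(-\bigO(\sqrt s+\lg r))$ for non-negative integer matrices with average entry $s/r$. For general real matrices, the best bound we know of is $\exp(-\bigO(s+\lg r))$, which follows from work of Singer and Sudan~\cite{SS}. The difficulty is that the entries may have wildly different magnitudes, and a norm sees only the largest ones.

\begin{table}[t]
\centering
\caption{Rigidity lower bounds for real $n\times n$ matrices at rank $r$. The last row is the case $m=n$, $\eps=n^{-1/2}$, which includes every Hadamard matrix.}
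\begin{tabular}{llll}
\toprule
Type & Rigidity & Ref. & Notes\\
\midrule
Hadamard & $\Omega(n^2/r)$ & \cite{KR} &\\
Cauchy & $\Omega((n^2/r)\lg(n/r))$ & \cite{SSS} & $r\ge\lg^2n$\\
Kronecker products & $(n^2/r)2^{\Omega(\sqrt{\lg r})}$ & \cite{Tom} & assumes a preprint\\
All JL sign matrices & $\Omega((n^2/r)\lg^{2-2\gamma}n)$ & Theorem~\ref{thm:jl} & $\lg^Cn\le r\le2^{(\frac12\lg n)^{1/C}}$\\
\bottomrule
\end{tabular}
\end{table}

\paragraph*{Our Contribution.}
We show that the JL property on just $n$ points forces a sign matrix past the barrier.

\begin{theorem}\label{thm:jl}
For every $0<\gamma<1$ there is a constant $C$ such that the following holds. Let $n^{-1/2}\le\eps\le1/2$ and $A\in\{-1,+1\}^{m\times n}$. Suppose that $x\mapsto Ax/\sqrt m$ preserves the squared distances among $e_1,\dots,e_n$ up to a factor $1\pm\eps$, and let
\[
\lg^Cn\le r\le2^{\lg^{1/C}(1/\eps)}.
\]
If $A=L+S$ for real matrices with $\rk L\le r$, then the number of non-zero entries of $S$ is at least
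\[
\frac{mn}{r}\bigl(\lg n\cdot\lg(1/\eps)\bigr)^{1-\gamma}.
\]
\end{theorem}

With $\eps=n^{-1/2}$ the theorem applies to all Hadamard matrices. It also applies to an explicit circulant matrix, the Paley matrix of prime order $n\equiv3\pmod4$, whose columns have pairwise inner products $-1$. To our knowledge, these are the first explicit matrices shown to beat $(n^2/r)\lg n$ over the reals at polylogarithmic rank. For the Walsh-Hadamard matrix, the bound of~\cite{Tom} is larger once $\lg r\gg(\lg\lg n)^2$.

Our second result gives Lovett's exponent with no assumption on the entries.

\begin{theorem}\label{thm:zero}
For every $\gamma>0$ there is a $c>0$ such that the following holds for all large $r$ and all $1\le s\le r^c$. If a real matrix has rank at most $r$ and at most a fraction $s/r$ of its entries is non-zero, then it has an all-zero submatrix containing at least a fraction
\[
\exp\bigl(-s^{1/2+\gamma}\lg^{16}r\bigr)\ \text{ of the rows and }\ \tfrac12\exp(-2\sqrt s)\ \text{ of the columns.}
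\]
\end{theorem}

Theorem~\ref{thm:zero} also limits dimensionality reduction that keeps most distances exact, even by non-linear maps (Corollary~\ref{cor:slack}).

Two questions remain open. Our ranks are too small to imply a superlinear lower bound on embedding time for general circuits. Also, Theorem~\ref{thm:zero} is not Lovett's full conjecture: it excludes $s>r^c$, and it loses a factor $s^\gamma\lg^{16}r$ in the exponent.

Several of our tools are standard. We use the scaling of Barthe~\cite{Bar} and Forster~\cite{For}. Scaling was used to bound rank from a zero pattern in~\cite{BDWY}. We also use leverage score sampling~\cite{SpS}, a rebuilding schedule in the style of Bentley and Saxe~\cite{BS}, and a pigeonhole over rounds of conditioning as in correlation rounding~\cite{BRS}. Lowering the density by passing to submatrices is the strategy of~\cite{Lov,HMST}.

\section{Near-Dependencies Among Few Rows}

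Both theorems follow from one statement. It finds a large submatrix in which a few random rows of $L$ have a combination that is not concentrated on their support in $S$. The \emph{density} of a matrix is its fraction of non-zero entries.

\begin{theorem}\label{thm:main}
For every integer $J\ge1$ there is a $0<c\le0.01$ such that the following holds for all large $r$ and all $1\le\kappa\le s\le r^c$. Let $L$ and $S$ be real matrices indexed by $X_0\times Y_0$, where $\rk L\le r$ and $S$ has density at most $s/r$. Then there are
\begin{itemize}
\item sets $X^*\subseteq X_0$ and $Y\subseteq Y_0$ with $|X^*|\ge|X_0|\exp(-\kappa^{1+1/J}\lg^{15}r)$ and $|Y|\ge|Y_0|\exp(-2s/\kappa)$,
\item weights $\omega_y\in(0,1]$ for $y\in Y$, at least $\frac67|Y|$ of which equal $1$,
\item weights $\xi_y\ge0$ for $y\in Y$ with $\sum_y\xi_y\le r^{0.01}|Y|$, and a positive integer $d\le r^{0.01}$,
\end{itemize}
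with the following properties. For each $x\in X^*$, the set $\Gamma(x):=\{y\in Y: S_{xy}\ne0\}$ has size at most $3s|Y|/r$. Furthermore, let $x_1,\dots,x_d$ be independent and uniform in $X^*$, and put $\Gamma:=\bigcup_i\Gamma(x_i)$. With probability at least $1/2$ there is a unit vector $\alpha\in\R^d$ such that
\begin{equation}\label{eq:cancel}
\sum_i\alpha_iS_{x_iy}=0\quad\text{whenever }\xi_y>0,
\end{equation}
and such that $w_y:=\sum_i\alpha_iL_{x_iy}$ satisfies
\begin{equation}\label{eq:spread}
\sum_{y\in Y}\omega_yw_y^2\le\sqrt r\Bigl(\sum_{y\in Y\setminus\Gamma}w_y^2+\sum_{y\in Y}\xi_yw_y^2\Bigr).
\end{equation}
\end{theorem}

We write $P_E$ for the orthogonal projection onto a subspace $E$, and $E\ominus E'$ for the orthogonal complement of $E'$ in $E$. Matrix norms are operator norms unless marked $F$ for Frobenius. Hidden constants may depend on $J$. Set
\[
K:=\lceil r^c\rceil,\quad D:=r^{1/10},\quad d:=K^3,\quad \sigma:=21s,\quad a:=16\kappa\ln r,\quad\theta:=\frac1{16\ln r}.
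\]
We take $c$ so small that $K^{9+(3J+11)(J+1)}\le D$ for large $r$. Then $d\le r^{0.01}$. Note that $s\le K$, and that $K$ exceeds any fixed power of $\lg r$ when $r$ is large.

The proof uses four lemmas. The first passes to a submatrix whose density cannot be lowered cheaply, and scales its columns.

\begin{lemma}\label{lem:scale}
There are $X\subseteq X_0$ and $Y\subseteq Y_0$ with $|X|\ge e^{-2}|X_0|$ and $|Y|\ge e^{-2s/\kappa}|Y_0|$ such that:
\begin{enumerate}
\item[(a)] Every row and every column of $S$ restricted to $X\times Y$ has density at most $3s/r$.
\item[(b)] For $T\subseteq X$ and $Y'\subseteq Y$ with $|Y'|=\nu|Y|>0$, the number $e(T,Y')$ of non-zeros of $S$ in $T\times Y'$ satisfies
\[
\frac{e(T,Y')}{|X||Y|}\le\frac\nu r\Bigl(\kappa\ln\frac e\nu+3s\frac{|T|}{|X|}\Bigr).
\]
\item[(c)] There are weights $\omega_y$ as in Theorem~\ref{thm:main}, and vectors $u_x,v_y\in\R^{r'}$ with $r'\le r$, such that
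\[
\langle u_x,v_y\rangle=\sqrt{\omega_y}\,L_{xy},\qquad\sum_{y\in Y}v_yv_y^T=I,\qquad\|v_y\|^2\le\lambda:=7r/|Y|.
\]
\end{enumerate}
\end{lemma}

For a row $x\in X$ and a subspace $E\subseteq\R^{r'}$, define
\[
Q_x:=\sum_{y\in\Gamma(x)}v_yv_y^T,\qquad\mu_x(E):=\tr(P_EQ_x).
\]
We call $\mu_x(E)$ the \emph{mass} of $x$ on $E$. It is monotone in $E$ and additive over orthogonal subspaces. The matrix $Q_x$ records the positions of the non-zeros in row $x$ and ignores their values. This is how we avoid the problem of magnitudes. By (a) and (c),
\begin{equation}\label{eq:Q}
\tr Q_x\le\lambda|\Gamma(x)|\le\sigma,\qquad\E_{x\in X}Q_x\preceq(3s/r)I.
\end{equation}

The second lemma says that a typical row has little mass on any subspace of small dimension.

\begin{lemma}\label{lem:mass}
There is a set $X_1\subseteq X$ with $|X_1|\ge|X|/2$ such that $\mu_x(E)\le a$ for all $x\in X_1$ and all $E$ with $\dim E\le D$.
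\end{lemma}

We use the mass as a potential. The next two lemmas repeatedly shrink the set of rows while enlarging a subspace common to them. Each unit of mass gained costs little, and there are only $a$ units to gain.

\begin{lemma}\label{lem:pin}
There are a set $X_2\subseteq X_1$ with $|X_2|\ge|X_1|\exp(-\bigO(a\lg^{13}r))$ and a subspace $E_*$ with $\dim E_*\le K^5$ such that $z^TQ_xz\le\theta\|z\|^2$ for all $x\in X_2$ and $z\perp E_*$.
\end{lemma}

\begin{lemma}\label{lem:query}
There are a set $X^*\subseteq X_2$ with $|X^*|\ge|X_2|\exp(-\bigO(a^{1+1/J}\lg^2r))$ and weights $\xi_y\ge0$ with $\sum_y\xi_y\le K^3|Y|$ such that:
\begin{enumerate}
\item[(a)] At most $d/2$ of the columns with $\xi_y>0$ lie in $\bigcup_{x\in X^*}\Gamma(x)$.
\item[(b)] For independent uniform $x_1,\dots,x_d\in X^*$, the following holds with probability at least $1/2$. Every subspace $W\subseteq\R^{r'}$ satisfying
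\begin{equation}\label{eq:W}
\sum_{y\in Y\setminus\Gamma}\langle u,v_y\rangle^2+\sum_{y\in Y}\xi_y\langle u,v_y\rangle^2\le r^{-1/2}\|u\|^2\quad\text{for all }u\in W
\end{equation}
has dimension less than $d/2$.
\end{enumerate}
\end{lemma}

We first derive the theorem, and then prove the lemmas in Sections~\ref{sec:scale}--\ref{sec:query}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Together, the lemmas shrink the set of rows by a factor $\exp(\bigO(\kappa^{1+1/J}\lg^{14}r))$. This gives the bound on $|X^*|$.

Fix $x_1,\dots,x_d$ for which the event in Lemma~\ref{lem:query}(b) holds. By part (a) of that lemma, the vectors $\alpha$ satisfying~\eqref{eq:cancel} form a space of dimension at least $d/2$. Suppose that every non-zero $\alpha$ in this space violates~\eqref{eq:spread}. The vector $u=\sum_i\alpha_iu_{x_i}$ has $\langle u,v_y\rangle^2=\omega_yw_y^2\le w_y^2$ and $\|u\|^2=\sum_y\omega_yw_y^2$. Hence $u$ satisfies~\eqref{eq:W} with strict inequality, and in particular $u\ne0$. These vectors $u$, together with $0$, thus form a subspace of dimension at least $d/2$ satisfying~\eqref{eq:W}. This is a contradiction.
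\end{proof}

\subsection{Choosing and Scaling a Submatrix}\label{sec:scale}

\begin{proof}[Proof of Lemma~\ref{lem:scale}]
Let $\rho(X',Y')$ be the density of $S$ on $X'\times Y'$, and let $\rk(Y')$ be the rank of $L$ on $X_0\times Y'$. Choose non-empty $X,Y$ minimising
\[
r\rho(X,Y)+s\ln\frac{|X_0|}{|X|}+\kappa\ln\frac{|Y_0|}{|Y|}+\frac sr\rk(Y).
\]
The value at $(X_0,Y_0)$ is at most $2s$, and all four terms are non-negative. This gives the size bounds, and $r\rho\le2s$ for $\rho:=\rho(X,Y)$. By minimality, all non-empty $X'\subseteq X$ and $Y'\subseteq Y$ satisfy
\begin{equation}\label{eq:min}
r\rho(X',Y')\ge r\rho-s\ln\frac{|X|}{|X'|}-\kappa\ln\frac{|Y|}{|Y'|}+\frac sr\bigl(\rk(Y)-\rk(Y')\bigr).
\end{equation}

\paragraph*{Densities.}
Deleting a row of density $\delta$ lowers $\rho$ by $(\delta-\rho)/(|X|-1)$. Since $\ln(|X|/(|X|-1))\le1/(|X|-1)$, inequality~\eqref{eq:min} gives $r\delta\le r\rho+s$. This also holds if $|X|=1$. In the same way, a column of density $\delta$ has $r\delta\le r\rho+\kappa$. This proves (a).

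For (b), put $\tau=|T|/|X|$. The case $\tau=1$ follows from (a). Otherwise, the column bound and~\eqref{eq:min} give
\begin{align*}
\frac{r\,e(T,Y')}{|X||Y'|}&=r\rho(X,Y')-(1-\tau)\,r\rho(X\setminus T,Y')\\
&\le r\rho+\kappa-(1-\tau)r\rho+s(1-\tau)\ln\tfrac1{1-\tau}+\kappa\ln\tfrac1\nu\ \le\ \kappa\ln\tfrac e\nu+3s\tau .
\end{align*}

\paragraph*{Scaling.}
We claim that every $Y'\subseteq Y$ satisfies
\begin{equation}\label{eq:corank}
\rk(Y)-\rk(Y')\le6r\,|Y\setminus Y'|/|Y|.
\end{equation}
Put $\delta=|Y\setminus Y'|/|Y|$. The claim is trivial for $\delta>1/2$. Otherwise $\rho(X,Y')\le(1+2\delta)\rho$ and $\ln(|Y|/|Y'|)\le2\delta$, and the claim follows from~\eqref{eq:min} with $X'=X$.

Let $r'=\rk(Y)$ and write $L_{xy}=\langle\tilde u_x,\tilde v_y\rangle$, where the $\tilde v_y$ with $y\in Y$ span $\R^{r'}$. If $r'=0$, take $\omega_y=1$. Otherwise, for $t\in[0,\infty)^Y$, put
\[
G(t):=\sum_ye^{-t_y}\tilde v_y\tilde v_y^T,\qquad g(t):=\ln\det G(t)+\lambda\sum_yt_y.
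\]
Choose a basis $Y_t\subseteq Y$ greedily in order of increasing $t_y$. By~\eqref{eq:corank},
\[
\sum_{y\in Y_t}t_y=\int_0^\infty\bigl(r'-\rk(\{y:t_y\le z\})\bigr)\,dz\le\frac{6r}{|Y|}\sum_yt_y.
\]
The Cauchy-Binet formula then bounds $g(t)$ from below by $(r/|Y|)\sum_yt_y$ minus a constant independent of $t$. So $g$ attains its minimum.

At a minimiser, set $\omega_y=e^{-t_y}$, $v_y=\sqrt{\omega_y}\,G^{-1/2}\tilde v_y$ and $u_x=G^{1/2}\tilde u_x$. The two identities in (c) hold by construction. The derivative $\partial g/\partial t_y=\lambda-\|v_y\|^2$ is non-negative, and it is zero when $t_y>0$. As $\sum_y\|v_y\|^2=r'$, at most $r/\lambda=|Y|/7$ columns have $t_y>0$.
\end{proof}

\subsection{Upper Bounding the Mass}

We show that a large mass would produce small sets of rows and columns with too many non-zeros between them.

\begin{proof}[Proof of Lemma~\ref{lem:mass}]
Let $P_x$ project onto the eigenvectors of $Q_x$ with eigenvalue at least $1/D$. If $\dim E\le D$, then $\mu_x(E)\le\tr(P_xQ_x)+1$. By Markov's inequality it suffices to prove $\E_x\tr(P_xQ_x)+1\le a/2$, where $x$ is uniform in $X$.

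Call $x$ and $x'$ \emph{related} if $\|P_xP_{x'}\|\ge1/(9s^2)$. This relation is symmetric. Let $T(x')$ be the set of rows related to $x'$. From $P_x\preceq DQ_x$ and~\eqref{eq:Q} we get $\E_x\tr(P_xP_{x'})\le3s\sigma D^2/r$ for every $x'$. Since $\|P_xP_{x'}\|^2\le\tr(P_xP_{x'})$, it follows that
\begin{equation}\label{eq:T}
3s\,|T(x')|/|X|=\bigO(s^7D^2/r)\le1 .
\end{equation}

Define $z_{xy}:=P_xv_y/\sqrt\lambda$ if $y\in\Gamma(x)$, and $z_{xy}:=0$ otherwise. Put $f_x(y):=\|z_{xy}\|^2\in[0,1]$ and
\[
\bar f:=\E_{x,y}f_x(y)=\E_x\tr(P_xQ_x)/(7r).
\]
For a fixed $y$ we have $\E_xf_x(y)=\langle\E_xz_{xy},v_y/\sqrt\lambda\rangle\le\|\E_xz_{xy}\|$. Therefore
\[
\bigl(\E_xf_x(y)\bigr)^2\le\E_{x,x'}\langle z_{xy},z_{x'y}\rangle .
\]
Only pairs with $y\in\Gamma(x)\cap\Gamma(x')$ contribute. An unrelated pair contributes at most $1/(9s^2)$, so all unrelated pairs contribute at most $(3s/r)^2/(9s^2)=r^{-2}$. A related pair contributes at most $(f_x(y)+f_{x'}(y))/2$. Using symmetry and averaging over $y$, we obtain
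\[
\bar f^2\le r^{-2}+\E_{x,x',y}\bigl[f_{x'}(y)\,\one[y\in\Gamma(x)]\,\one[x\in T(x')]\bigr]
=r^{-2}+\E_{x'}\int_0^1\frac{e(T(x'),Y_{x',t})}{|X||Y|}\,dt,
\]
where $Y_{x',t}:=\{y:f_{x'}(y)>t\}$.

The relative sizes of the sets $Y_{x',t}$ average to $\bar f$. Lemma~\ref{lem:scale}(b), inequality~\eqref{eq:T} and the concavity of $\nu\mapsto\nu\ln(e/\nu)$ now give
\[
(r\bar f)^2\le1+r\bar f\bigl(\kappa\ln(e/\bar f)+1\bigr).
\]
If $r\bar f\ge1$, this yields $r\bar f\le\kappa\ln(er)+2$. That bound is trivial otherwise. Hence $\E_x\tr(P_xQ_x)+1\le7\kappa\ln(er)+15\le a/2$.
\end{proof}

\subsection{Removing the Large Eigenvalues}

Let $\ell:=\lceil\lg r\rceil+1$ and $\beta:=\theta/\ell^2=\Theta(\lg^{-3}r)$. Lemma~\ref{lem:pin} follows by iterating the next statement.

\begin{lemma}\label{lem:step}
Let $X'\subseteq X$ be non-empty and let $E$ be a subspace. Suppose that each $x\in X'$ has a unit vector $z_x\perp E$ with $z_x^TQ_xz_x>\theta$. Then there is a subspace $E'\perp E$ with $\dim E'\le64\sigma^3/\beta^8$ such that $\mu_x(E')\ge\beta^4/8$ for at least $|X'|/r^2$ rows $x\in X'$.
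\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:pin}]
Start with the rows $X_1$ and $E=\{0\}$. If at least half of the current rows satisfy the desired bound with $E_*=E$, output those rows. Otherwise, apply Lemma~\ref{lem:step} to the violating rows, keep the rows it provides, and replace $E$ by $E+E'$.

After $i$ steps, every current row has $\mu_x(E)\ge i\beta^4/8$. By~\eqref{eq:Q} we get $i\le8\sigma/\beta^4$, so $\dim E\le512\sigma^4/\beta^{12}\le K^5\le D$. Lemma~\ref{lem:mass} therefore applies and gives $i\le8a/\beta^4=\bigO(a\lg^{12}r)$. Each step shrinks the set of rows by a factor of at most $2r^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Here $x$ and $x'$ are independent and uniform in $X'$. The matrix $\E z_xz_x^T$ has trace $1$. Split $E^\perp$ into at most $\ell$ orthogonal parts according to its eigenvalues: one part for each range $(2^{-j-1},2^{-j}]$ with $0\le j<\lceil\lg r\rceil$, and one for the remaining eigenvalues, which are at most $1/r$. On a part of dimension $k$, all eigenvalues are at most $2/k$.

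By Cauchy-Schwarz, $z_x^TQ_xz_x\le\ell\sum_U(P_Uz_x)^TQ_x(P_Uz_x)$, where $U$ runs over the parts. So for some part $U$, of dimension $k$ say, the vectors $g_x:=P_Uz_x$ satisfy
\[
\|g_x\|\le1,\qquad\E\,g_x^TQ_xg_x\ge\beta,\qquad\E\,g_xg_x^T\preceq(2/k)P_U .
\]

Define $\psi_x\in\R^Y$ by $\psi_x(y):=\langle g_x,v_y\rangle\one[y\in\Gamma(x)]$. The map $\psi\mapsto P_U\sum_y\psi(y)v_y$ is a contraction into the $k$-dimensional space $U$. It sends $\psi_x$ to $P_UQ_xg_x$, which has norm at least $g_x^TQ_xg_x$. A $k\times k$ matrix $M$ has $\|M\|_F^2\ge(\tr M)^2/k$, so
\[
\E\langle\psi_x,\psi_{x'}\rangle^2=\|\E\,\psi_x\psi_x^T\|_F^2\ge\bigl(\E\|P_UQ_xg_x\|^2\bigr)^2/k\ge\beta^4/k.
\]
The inner product $\langle\psi_x,\psi_{x'}\rangle$ is a sum over $\Gamma(x)\cap\Gamma(x')$. By Cauchy-Schwarz, its square is at most $(g_x^TQ_{x'}g_x)(g_{x'}^TQ_xg_{x'})$.

Now let
\[
R_y:=\tfrac k2\,\E_{x'}\bigl[g_{x'}g_{x'}^T\one[y\in\Gamma(x')]\bigr],\qquad\pi(x,y):=\langle g_x,v_y\rangle^2/|X'| .
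\]
Then $0\preceq R_y\preceq P_U$, and $\pi$ has total weight at most $1$. We have
\begin{align*}
\sum_{x,y}\pi(x,y)\tr(R_yQ_x)&=\tfrac k2\,\E\bigl[(g_x^TQ_{x'}g_x)(g_{x'}^TQ_xg_{x'})\bigr]\ge\beta^4/2,\\
\sum_{x,y}\pi(x,y)\tr R_y&\le\tfrac k2\,\E\,g_x^TQ_{x'}g_x\le\sigma .
\end{align*}
Since $\tr(R_yQ_x)\le\sigma$, the pairs with $\tr(R_yQ_x)\ge\beta^4/4$ have weight at least $\beta^4/(4\sigma)$. The pairs with $\tr R_y>8\sigma^2/\beta^4$ have weight at most $\beta^4/(8\sigma)$. Finally, $\pi(x,y)\le\|v_y\|^2/|X'|$ and $\sum_y\|v_y\|^2\le r$. Hence some $y$ has $\tr R_y\le8\sigma^2/\beta^4$, and has $\tr(R_yQ_x)\ge\beta^4/4$ for at least a fraction $\beta^4/(8\sigma r)\ge r^{-2}$ of the rows.

Let $E'\subseteq U$ be spanned by the eigenvectors of this $R_y$ with eigenvalue at least $\beta^4/(8\sigma)$. Its dimension is at most $64\sigma^3/\beta^8$. As $R_y\preceq P_{E'}+\frac{\beta^4}{8\sigma}I$, each of these rows has $\mu_x(E')\ge\beta^4/8$.
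\end{proof}

\subsection{Querying Columns}\label{sec:query}

We partition $X_2$ by a decision tree whose queries ask whether $y\in\Gamma(x)$. The queried columns are chosen so that a vector which is small on them is small on the directions common to the remaining rows. The answers may reveal new common directions, so we repeat. There are $\bigO(a)$ rounds. Starting afresh in every round would cost about $a^2$ positive answers, and a schedule with $J$ levels lowers this to about $a^{1+1/J}$.

We use the matrix Chernoff bounds~\cite[Theorem 1.1]{Tro}. Let $M$ be a sum of independent positive semidefinite matrices of order at most $r$, each of norm at most $R$. Suppose the eigenvalues of $\E M$ lie in $[\mu_-,\mu_+]$. Then, for $z\ge\mu_+$,
\begin{equation}\label{eq:chernoff}
\Pr[\lambda_{\min}(M)\le\mu_-/2]\le re^{-\mu_-/(8R)},\qquad\Pr[\|M\|\ge z]\le r(e\mu_+/z)^{z/R}.
\end{equation}
The following lemma describes one round.

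\begin{lemma}\label{lem:sample}
Let $V^-\subseteq V\subseteq V^+$ be subspaces and let $X'\subseteq X$ be non-empty. There are a set $Z\subseteq Y$ with $|Z|\le r^2$, positive weights $(\zeta_y)_{y\in Z}$ of sum at most $5|Y|$, and a subspace $F\perp V^+$ with $\dim F\le\dim V-\dim V^-$, such that
\begin{align}
\E_{x\in X'}|Z\cap\Gamma(x)|&\le\frac5\theta\bigl(\E_{x\in X'}\,\mu_x(V^+\ominus V^-)+1\bigr),\label{eq:hits}\\
P_V&\preceq K^3(P_{V^-}+\Sigma+P_F),\qquad\text{where }\Sigma:=\sum_{y\in Z}\zeta_yv_yv_y^T.\label{eq:recover}
\end{align}
\end{lemma}

\begin{proof}
Put $G=V^+\ominus V^-$. Include each $y$ in $Z$ independently with probability
\[
p_y:=\min\bigl\{1,\ (\|P_Gv_y\|^2+\lambda/\sigma)/\theta\bigr\},
\]
and set $\zeta_y=1/p_y$, so that $\E\Sigma=I$. A term with $p_y<1$ has norm at most $\theta\sigma$, and its compression to $G$ has norm at most $\theta$. The terms with $p_y=1$ are deterministic and can be split into arbitrarily small pieces. By~\eqref{eq:chernoff}, with probability at least $1-2/r$ we have $P_G\Sigma P_G\succeq P_G/2$ and $\|\Sigma\|\le\sigma$.

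We also have $\E|Z|\le2r/\theta$ and $\E\sum_{y\in Z}\zeta_y=|Y|$. By~\eqref{eq:Q}, $\sum_{y\in\Gamma(x)}p_y\le(\mu_x(G)+1)/\theta$. Markov's inequality shows that the bound on $|Z|$, the bound on the weights, and~\eqref{eq:hits} each fail with probability at most $1/5$. Fix a $Z$ with all these properties.

Let $M:=P_{V\ominus V^-}(P_G\Sigma P_G)^{-1}P_G\Sigma$, where the inverse is taken on $G$. Then $MP_G=P_{V\ominus V^-}$, $\|M\|\le2\sigma$, and $\|Mu\|^2\le4\sigma\,u^T\Sigma u$. Let $F$ be the row space of $M(I-P_{V^+})$. It is orthogonal to $V^+$ and has dimension at most $\dim V-\dim V^-$. Every $u$ satisfies
\[
P_{V\ominus V^-}u=Mu-MP_{V^-}u-M(I-P_{V^+})P_Fu .
\]
Thus $\|P_Vu\|^2\le13\sigma^2(\|P_{V^-}u\|^2+u^T\Sigma u+\|P_Fu\|^2)$, and $13\sigma^2\le K^3$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:query}]
Let $B:=\lceil(1000a)^{1/J}\rceil$ and $h:=B^J$. Then $h\ge1000a$, $h=\bigO(a)$ and $h\le K^2$. The tree has rounds $t=0,\dots,h-1$. The \emph{cell} of a row at time $t$ consists of the rows of $X_2$ that gave the same answers as it in rounds $0,\dots,t-1$. All objects indexed by $t$ below are functions of this cell.

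\paragraph*{Schedule.}
For $0\le j\le J+1$, put $D_j:=K^{6+(3J+11)j}$. Let $\bar Q_t$ be the average of $Q_x$ over the cell at time $t$. Fix an orthonormal eigenbasis of $\bar Q_t$, in order of decreasing eigenvalue, and let $H_j(t)$ be the span of its first $\min\{D_j,r'\}$ vectors. By~\eqref{eq:Q},
\begin{equation}\label{eq:tail}
z^T\bar Q_tz\le(\sigma/D_j)\|z\|^2\quad\text{for }z\perp H_j(t).
\end{equation}
Let $U_j(t):=E_*+\sum_{i\le t}H_j(i)$. These spaces increase in $j$ and in $t$, and $\dim U_j(t)\le K^3D_j\le D$ for $t\le h$.

The \emph{level} $j(t)$ is the largest $j\le J$ such that $B^j$ divides $t$. For $0<t<h$, the \emph{parent} $p(t)$ is the largest multiple of $B^{j(t)+1}$ below $t$. Set $p(0):=-1$, $V(-1):=\{0\}$ and
\[
V(t):=\sum_{i=0}^tU_{j(i)}(i)\qquad(0\le t\le h).
\]
Times in $(p(t),t]$ have level at most $j(t)$, so $V(t)=V(p(t))+U_{j(t)}(t)$. In round $t$, we apply Lemma~\ref{lem:sample} to the current cell and the spaces
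\[
V(p(t))\ \subseteq\ V(t)\ \subseteq\ V^+(t):=V(p(t))+U_{j(t)+1}(t).
\]
This gives $Z_t$, $\Sigma_t$ and $F_t$. We then query every column of $Z_t$.

\paragraph*{Cost.}
Fix $x\in X_2$. Suppose $0<t<h$ has level $j$ and parent $p$. The time $p+B^{j+1}\le h$ has level at least $j+1$, so $V^+(t)\subseteq V(p+B^{j+1})$. Hence
\[
\mu_x\bigl(V^+(t)\ominus V(p)\bigr)\le\mu_x\bigl(V(p+B^{j+1})\bigr)-\mu_x\bigl(V(p)\bigr).
\]
Each $p$ is the parent of fewer than $B$ times of level $j$. The sum over all times of level $j$ therefore telescopes to at most $B\mu_x(V(h))\le Ba$, by Lemma~\ref{lem:mass}. Round $0$ contributes at most $a$.

From now on, let $x$ be uniform in $X_2$. By~\eqref{eq:hits}, the expected total number of positive answers is at most
\[
k:=\frac5\theta(JBa+a+h)=\bigO(a^{1+1/J}\lg r).
\]

\paragraph*{Choosing a Cell.}
Following parents from $t$ reaches $-1$ in at most $J+1$ steps. Iterating~\eqref{eq:recover} gives
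\begin{equation}\label{eq:chain}
P_{V(t)}\preceq K^{3J+3}\sum_{i\le t}(\Sigma_i+P_{F_i}).
\end{equation}
The space $F_i$ is determined by the cell at time $i$. It is orthogonal to $H_{j(i)+1}(i)$ and has dimension at most $K^3D_{j(i)}$. So~\eqref{eq:tail} gives
\[
\E\,\mu_x(F_i)\le K^3D_{j(i)}\,\sigma/D_{j(i)+1}\le K^{-3J-6}.
\]
Since $\mu_x(V(h))\le a$, there is a round $t$ with $\E\,\mu_x(V(t+1)\ominus V(t))\le a/h\le1/1000$. Fix this $t$ and define
\[
\Delta(x):=\mu_x\bigl(V(t+1)\ominus V(t)\bigr)+K^{3J+3}\sum_{i\le t}\mu_x(F_i).
\]
Then $\E\Delta\le1/1000+1/K\le1/500$.

Consider the cells at time $t+1$. Those on which $\Delta$ averages more than $1/100$ cover at most a fifth of $X_2$. The same is true of those with more than $5k$ positive answers. Any other cell is identified by listing, round by round, the positions of its positive answers within $Z_i$. As $|Z_i|\le r^2$, there are $r^{\bigO(k+h)}$ such lists. Hence one of these other cells, $X^*$, has size at least $|X_2|\exp(-\bigO(a^{1+1/J}\lg^2r))$.

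Let $\xi_y$ be the total weight given to $y$ in rounds $0,\dots,t$ on the path to $X^*$. Then $\sum_y\xi_y\le5h|Y|\le K^3|Y|$ and $\sum_y\xi_yv_yv_y^T=\sum_{i\le t}\Sigma_i$. All rows of $X^*$ gave the same answers, at most $5k\le d/2$ of which were positive. This proves (a).

\paragraph*{Bounding the Dimension.}
Draw $x_1,\dots,x_d$ from $X^*$, and put $Q:=\sum_lQ_{x_l}$ and $P:=I-P_{V(t+1)}$. The space $V(t+1)$ contains $E_*$ and $H_0(t+1)$. By Lemma~\ref{lem:pin} and~\eqref{eq:tail}, each $PQ_{x_l}P$ has norm at most $\theta$, and $\|\E\,PQP\|\le d\sigma/D_0\le1/100$. By~\eqref{eq:chernoff} and Markov's inequality, with probability at least $9/10-1/r$ we have
\[
\|PQP\|\le1/8\qquad\text{and}\qquad\sum_l\Delta(x_l)\le d/10 .
\]

Assume this, and let $W$ satisfy~\eqref{eq:W}. Write $\eta=r^{-1/2}$ and $Q_\Gamma=\sum_{y\in\Gamma}v_yv_y^T$. Then $Q_\Gamma\preceq I$, $Q_\Gamma\preceq Q$ and $P_W(I-Q_\Gamma)P_W\preceq\eta I$. For every $z$,
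\[
\|P_Wz\|\le\|Q_\Gamma z\|+\|P_W(I-Q_\Gamma)z\|\le\sqrt{z^TQz}+\sqrt\eta\,\|z\| .
\]
Therefore
\begin{equation}\label{eq:dom}
P_W\preceq2Q+2\eta I.
\end{equation}
We split $\dim W=\tr P_W$ according to $I=P_{V(t)}+P_{V(t+1)\ominus V(t)}+P$. By~\eqref{eq:dom}, the last part is
\[
\tr(P_WP)\le\|PP_WP\|\dim W\le(1/4+2\eta)\dim W .
\]
For the first two parts we use~\eqref{eq:chain}. The terms with $\Sigma_i$ are bounded by~\eqref{eq:W}. The remaining terms involve projections of rank at most $D$ and are bounded by~\eqref{eq:dom}. The two parts thus sum to at most
\[
K^{3J+3}\eta\dim W+2\sum_l\Delta(x_l)+2\eta D\,(1+K^{3J+3}h).
\]
Since $K^{3J+3}h\le D=r^{1/10}$, we conclude that $\dim W\le\frac12\dim W+d/5+1$. Hence $\dim W\le2d/5+2<d/2$, which proves (b).
\end{proof}

\section{Lower Bound for Zero Submatrices}

When $L=S$, the near-dependency from Theorem~\ref{thm:main} is an exact one.

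\begin{proof}[Proof of Theorem~\ref{thm:zero}]
Apply Theorem~\ref{thm:main} with $L=S$, $J=\lceil1/\gamma\rceil$ and $\kappa=\sqrt s$. The vector $w$ vanishes outside $\Gamma$. By~\eqref{eq:cancel}, it also vanishes wherever $\xi_y>0$. The right-hand side of~\eqref{eq:spread} is therefore zero. As all $\omega_y$ are positive, $w$ vanishes on $Y$.

So with probability at least $1/2$, the rows $x_1,\dots,x_d$ restricted to $Y$ are linearly dependent. For some $i$, row $x_i$ then lies in the span of the earlier rows with probability at least $1/(2d)$. Fix $x_1,\dots,x_{i-1}$ whose span contains at least $|X^*|/(2d)$ rows of $X^*$. All these rows vanish on $Y\setminus\bigcup_{l<i}\Gamma(x_l)$, which has size at least $(1-3sd/r)|Y|\ge|Y|/2$. The bounds on $|X^*|$ and $|Y|$ finish the proof.
\end{proof}

\begin{corollary}\label{cor:slack}
For every $0<\gamma<1$ there is a $C$ such that the following holds when $N\ge4$ and $\lg^CN\le n\le2^{\lg^{1/C}N}$. Take any $N$ points in $\R^n$, no $n+1$ of them on a hyperplane. Every map $f$ from these points to $\R^{n-1}$ changes at least a fraction $(\lg N)^{2-\gamma}/(2n+2)$ of the pairwise distances.
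\end{corollary}

\begin{proof}
The matrix $S_{xy}=\|x-y\|^2-\|f(x)-f(y)\|^2$ has rank at most $r=2n+2$. Suppose the claim fails, and apply Theorem~\ref{thm:zero} with $s=(\lg N)^{2-\gamma}$ and with $\gamma/8$ in place of $\gamma$. We have $s^{1/2+\gamma/8}\le(\lg N)^{1-\gamma/4}$. For large $C$, we thus get an all-zero submatrix $X'\times Y'$ with both sides of size at least $\sqrt N>n$.

Fix $x_0\in X'$ and $y_0\in Y'$. On $X'\times Y'$ we have
\[
\langle x-x_0,y-y_0\rangle=\langle f(x)-f(x_0),f(y)-f(y_0)\rangle .
\]
Both $X'$ and $Y'$ affinely span $\R^n$, so the left side is a matrix of rank $n$. The right side has rank at most $n-1$, a contradiction.
\end{proof}

\section{Lower Bound for Johnson-Lindenstrauss Matrices}

For a JL matrix, Theorem~\ref{thm:main} gives a combination of few columns in which the large entries of $S$ have mostly cancelled. We show that this contradicts the near-orthogonality of the columns.

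\begin{proof}[Proof of Theorem~\ref{thm:jl}]
Transpose all matrices, so that $X_0=[n]$, $Y_0=[m]$, and $A$ has rows $A_x\in\{-1,+1\}^m$. The JL property says that $|\langle A_x,A_{x'}\rangle|\le\eps m$ for $x\ne x'$. Set
\[
J=\lceil1/\gamma\rceil,\qquad\kappa=(\lg n)^{1-\gamma},\qquad s=\bigl(\lg n\cdot\lg(1/\eps)\bigr)^{1-\gamma},
\]
and suppose that $S$ has density at most $s/r$.

We have $r\ge2^C$ and $s\le r^{2/C}$, so Theorem~\ref{thm:main} applies when $C$ is large. We also have $\kappa^{1+1/J}\le(\lg n)^{1-\gamma^2}$ and $\lg n\ge\lg(1/\eps)\ge\lg^Cr$. For large $C$, the sets from the theorem therefore satisfy
\[
|X^*|\ge\sqrt n\ge1/\eps,\qquad|Y|\ge\sqrt\eps\,m\ge r^3\eps m .
\]

Equip $\R^Y$ with the inner product $\langle g,g'\rangle_\omega=\sum_y\omega_yg_yg'_y$. The ordinary Gram matrix of $(A_x)_{x\in X^*}$ has norm at most $m(1+\eps|X^*|)\le2\eps m|X^*|$. As $\omega_y\le1$, every $g\in\R^Y$ satisfies
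\[
\E_{x\in X^*}\langle A_x,g\rangle_\omega^2\le2\eps m\|g\|_\omega^2\le2r^{-3}|Y|\,\|g\|_\omega^2 .
\]
Let $\Pi$ be the $\omega$-orthogonal projection onto the row space of $L$ restricted to $Y$. Apply the last inequality to an orthonormal basis of this space, and also to $g=A_{x'}$. By Markov's inequality, random $x_1,\dots,x_d\in X^*$ satisfy
\begin{equation}\label{eq:typical}
\sum_i\|\Pi A_{x_i}\|_\omega^2\le|Y|/r,\qquad\sum_{i\ne j}\langle A_{x_i},A_{x_j}\rangle_\omega^2\le|Y|^2/r,
\end{equation}
except with probability at most $2d/r+2d^2/r^2<1/2$. Fix a tuple for which~\eqref{eq:typical} holds and the vector $\alpha$ of Theorem~\ref{thm:main} exists. Let $b=\sum_i\alpha_iA_{x_i}$, restricted to $Y$. Each $\|A_x\|_\omega^2$ is at least $\frac67|Y|$, so~\eqref{eq:typical} gives
\[
\|b\|_\omega^2\ge|Y|/2,\qquad\|\Pi b\|_\omega^2\le|Y|/r .
\]

We have $b_y^2\le d$ for every $y$. Moreover $w_y=b_y$ outside $\Gamma$ and, by~\eqref{eq:cancel}, wherever $\xi_y>0$. Hence~\eqref{eq:spread} yields
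\[
\|w\|_\omega^2\le\sqrt r\,d\,(1+r^{0.01})|Y|\le r^{0.6}|Y| .
\]
Similarly, $\|b\|_\omega^2\le r^{0.6}|Y|$ and $\|b\one_\Gamma\|_\omega^2\le3sd^2|Y|/r\le r^{-0.9}|Y|$. Since $w$ lies in the row space of $L$ and $b-w$ is supported on $\Gamma$,
\[
\frac{|Y|}2\le\|b\|_\omega^2=\langle\Pi b,w\rangle_\omega+\langle b\one_\Gamma,b-w\rangle_\omega\le\bigl(r^{-0.2}+2r^{-0.15}\bigr)|Y| .
\]
This is false for large $r$, which proves the theorem.
\end{proof}

\end{document}
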